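# NP-hardness of the Hartree-Fock problem for neutral molecules

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the closed-shell Hartree-Fock model of a neutral molecule made of $M$ hydrogen atoms. The model is posed on $L^2(\mathbb R^3)$ with Coulomb interactions, so that its only input is the list of nuclear positions. We prove that its ground state energy is NP-hard to approximate, even with an error of $M^{1-\delta}$ Hartree. Earlier hardness results for Hartree-Fock theory encode the instance in artificial coefficients or in an artificial basis. The proof rests on an analysis of the dissociation regime. At leading order, the minimization over projectors reduces exactly to a maximum-weight matching problem. Ties between matchings are broken at seventh order in the inverse bond length by a dipolar interaction, which can encode MAX-CUT. We also describe the resulting local minimizers, and prove hardness for unrestricted and correlated variational models of positive ions.

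## 1. Introduction

We study the computational cost of the closed-shell (restricted) Hartree-Fock problem
$$
I(X)=\inf\big\{E_X(P)\ \big|\ P^2=P=P^*,\ \operatorname{Tr}P=N\big\}\tag{1.1}
$$
for a molecule with $M=2N$ electrons and $M$ protons located at the points $X_i$ of a set $X\subset\mathbb R^3$. The operator $P$ acts on $L^2(\mathbb R^3)$ and, in atomic units,
$$
E_X(P)=\operatorname{Tr}(-\Delta P)-\int V_X\rho+\frac12D(\rho,\rho)-\iint\frac{|P(x,y)|^2}{|x-y|}\,dx\,dy+U_X .
$$
Here $\rho(x)=2P(x,x)$ is the density, and
$$
V_X(x)=\sum_i\frac1{|x-X_i|},\qquad U_X=\sum_{i<j}\frac1{|X_i-X_j|},\qquad D(f,g)=\iint\frac{f(x)g(y)}{|x-y|}\,dx\,dy .
$$

After discretization, (1.1) is the minimization of a quadratic function on a Grassmann manifold. It is solved in practice by self-consistent field (SCF) iterations [15, 16] or by direct minimization, at a polynomial cost per step. The convergence of these methods to critical points is studied in [4, 10]. Cancès, Kemlin and Levitt [3] determined their rates near a nondegenerate local minimizer, with a view to deciding which class should be preferred. Since the problem is not convex, such results leave a prior question open. Can any algorithm, of either class, be guaranteed to reach the ground state of a molecule in polynomial time?

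Negative answers are known for abstract versions of the problem. Schuch and Verstraete [17] proved NP-completeness when the one- and two-body coefficients are arbitrary, and Whitfield and Zimborás [18] did so for translation-invariant coefficients. O'Gorman, Irani, Whitfield and Fefferman [13] obtained it with true Coulomb integrals, but their instance is encoded in the basis set, which does not approximate the ground state. They asked whether electronic structure remains hard in a complete basis, with a potential created by point nuclei alone. For the many-body Schrödinger equation, QMA-hardness in this setting is the subject of the recent preprint [14]. That statement does not settle the question for Hartree-Fock theory, whose energy is only an upper bound on the many-body energy.

The purpose of this paper is to answer the question for (1.1). We show in Theorem 3.4 that, for any $\delta>0$, **no polynomial-time algorithm computes $I(X)$ within $M^{1-\delta}$, unless P = NP.** The molecules we use are neutral, contain only hydrogen, and are subsets of a cubic lattice whose spacing $R$ is polynomial in $M$.

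Neutral atoms exert no classical forces on each other at leading order, so the hardness has to come from the exchange term. It is well known that the restricted model dissociates $\mathrm H_2$ incorrectly (see [6] for a rigorous account), and that it can produce bond alternation in rings [5]. We show that its low-energy states on our lattices pair the atoms according to a perfect matching $\pi$, called a Kekulé structure in chemistry. More precisely,
$$
I(X)=N\,I_2(R)+\frac{p^2}{R^7}\min_\pi W(\pi)+O\Big(\frac{M^3}{R^8}\Big).\tag{1.2}
$$
In this formula, $I_2(R)$ is the energy of $\mathrm H_2$ at bond length $R$, and $p>0$ is a constant. The quantity $W(\pi)$ is the interaction energy of unit dipoles pointing from each atom to its partner.

The paper is organized as follows. In Section 2, we construct trial states and prove preparatory lemmas. In Section 3, we identify the leading order of the dissociation limit for an arbitrary geometry, which turns out to be computable in polynomial time. We then prove (1.2) and the hardness theorem, and discuss the consequences for descent methods. Section 4 deals with unrestricted and correlated models, and Section 5 lists the limitations of our results.

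## 2. Closed-shell states of distant atoms

Let $\mathcal K$ be the set of self-adjoint operators with $0\le P\le1$ and $\operatorname{Tr}((1-\Delta)P)<\infty$, and let $\mathcal M_N\subset\mathcal K$ be the set of rank-$N$ projectors. Our trial states are real and our lower bounds hold for complex $P$, so the results cover both settings. We write $\|\cdot\|$ for the $L^2$ norm and $\|\cdot\|_{\rm F}$ for the Hilbert-Schmidt norm. The constants $c,C>0$ and those implied by $O(\cdot)$ are universal.

For $P\in\mathcal K$, the Hoffmann-Ostenhof inequality [9] and the Cauchy-Schwarz inequality give
$$
\operatorname{Tr}(-\Delta P)\ge\tfrac12\|\nabla\sqrt\rho\|^2,\qquad |P(x,y)|^2\le\tfrac14\rho(x)\rho(y).\tag{2.1}
$$

We will use two assumptions. The first is in force throughout this section.

**Assumption 2.1.** *The nuclei are at mutual distances at least $R$, where $R\ge C_0M^2$ and $C_0$ is a large universal constant.*

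**Assumption 2.2.** *We have $X=R\Lambda$ with $\Lambda\subset\mathbb Z^3$. The graph on $\Lambda$ in which $i\sim j$ when $|i-j|=1$ has a perfect matching and no cycle of length four.*

Under Assumption 2.2, we set $X_i=Ri$, and we call two sites *distant* if they are neither equal nor adjacent. We also use the following notation:

- $r=\sqrt R$, $B_i=B(X_i,r)$, and $B_0=\mathbb R^3\setminus\bigcup_iB_i$;
- $P_{ij}=1_{B_i}P1_{B_j}$, $b_{ij}=\|P_{ij}\|_{\rm F}$, $t_i=\frac12\int_{B_i}\rho$, and $t_0=\frac12\int_{B_0}\rho$;
- for a set $A$ of nuclei, $B_A=\bigcup_{i\in A}B_i$ and $t_A=\sum_{i\in A}t_i$.

Sums over $i$ and $j$ run over the nuclei only.

### 2.1. Trial states

The relevant atomic problem is
$$
E_{\rm at}=\min_{\|\phi\|=1}\mathcal A(\phi),\qquad \mathcal A(\phi)=\frac12\|\nabla\phi\|^2-\int\frac{\phi^2}{|y|}+\frac14D(\phi^2,\phi^2).
$$
Up to scaling, this is the Hartree problem for helium. It has a unique positive minimizer $u$, which is radial, belongs to $H^2$ and decays exponentially [2, 11]. Setting
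$$
h[v]=-\tfrac12\Delta-|y|^{-1}+\tfrac12v^2*|y|^{-1},\qquad h=h[u],
$$
we have $hu=\mu u$. As $u>0$, $\mu$ is the lowest eigenvalue of $h$ and is simple. Newton's theorem gives $h\le-\frac12\Delta-\frac1{2|y|}$, so that $\mu\le-\frac18$. In particular, $h-\mu\ge c$ on $u^\perp$.

An atom paired with another one in the direction $\omega$ feels half of the nuclear charge of its partner, and becomes polarized. The following lemma is proved in the Appendix.

**Lemma 2.3.** *There is $p>0$ such that the following holds for $R$ large. There are real normalized functions $v_0$ and $v_\omega$ ($\omega\in\mathbb S^2$), supported in $B(0,r)$, with $v_0$ radial and $v_\omega$ covariant under rotations, such that:*

1. $\|v_0-u\|_{H^2}\le Ce^{-cr}$ *and* $\|v_\omega-u\|_{H^2}\le CR^{-2}$;
2. $\big\|\big(h[v_\omega]-\frac1{2|y-R\omega|}-\mu+\frac1{2R}\big)v_\omega\big\|\le CR^{-4}$;
3. *the function $\sigma_\omega=v_\omega^2-v_0^2$ satisfies*
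$$
\int\sigma_\omega=0,\qquad\int y\,\sigma_\omega=pR^{-2}\omega+O(R^{-3}),\qquad\int(1+|y|^2)|\sigma_\omega|\le CR^{-2}.
$$

Under Assumption 2.2, let $\pi$ be a perfect matching, viewed as a partition of $\Lambda$ into pairs $\{i,i'\}$, and let $\omega_i=i'-i$. We define
$$
\Phi_\pi=\sum_iv_{\omega_i}(\cdot-X_i),\qquad P_\pi=\frac12\sum_{A\in\pi}|1_{B_A}\Phi_\pi\rangle\langle1_{B_A}\Phi_\pi|\in\mathcal M_N .
$$
The dipolar energy of $\pi$ is
$$
W(\pi)=\sum_{\{i,j\}\notin\pi}T(i-j;\omega_i,\omega_j),\qquad T(z;\omega,\omega')=\frac{\omega\cdot\omega'}{|z|^3}-3\frac{(\omega\cdot z)(\omega'\cdot z)}{|z|^5},
$$
where the sum runs over unordered pairs of distinct sites. Note that $|T|\le2|z|^{-3}$.

Let $\sigma_i=\sigma_{\omega_i}(\cdot-X_i)$. By Newton's theorem, two atoms from different pairs interact through $D(\sigma_i,\sigma_j)$. Taylor's formula and Lemma 2.3(3) give
$$
D(\sigma_i,\sigma_j)=p^2R^{-7}T(i-j;\omega_i,\omega_j)+O(R^{-8}).
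$$
Each pair contributes the same amount
$$
\varepsilon(R)=2\mathcal A(v_\omega)+D(\sigma_i,\sigma_{i'})-\tfrac12D(1_{B_i}\Phi_\pi^2,1_{B_{i'}}\Phi_\pi^2).
$$
Therefore
$$
E_X(P_\pi)=N\varepsilon(R)+p^2R^{-7}W(\pi)+O(M^2R^{-8}),\qquad\varepsilon(R)=2E_{\rm at}-\frac1{2R}+O(R^{-2}).\tag{2.2}
$$

### 2.2. A functional of the density

In this subsection, $\pi$ is either a perfect matching as above, or the partition $\pi_0$ of the nuclei into singletons. In the latter case we set $\Phi_{\pi_0}=\sum_iv_0(\cdot-X_i)$. Define
$$
D_\pi(f,g)=\sum_{A,A'\in\pi,\ A\ne A'}D(1_{B_A}f,1_{B_{A'}}g),
$$
$$
F_\pi(\phi)=\frac12\|\nabla\phi\|^2-\int V_X\phi^2+\frac14(D+D_\pi)(\phi^2,\phi^2)+U_X .
$$
The mean-field operator of $F_\pi$ at $\Phi_\pi$ is
$$
H_\pi=-\tfrac12\Delta-V_X+\tfrac12\Phi_\pi^2*|x|^{-1}+\tfrac12\sum_{A\ne A'}1_{B_A}\big((1_{B_{A'}}\Phi_\pi^2)*|x|^{-1}\big).
$$

For $\pi_0$, Newton's theorem shows that the atoms do not interact, so that
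$$
F_{\pi_0}(\Phi_{\pi_0})=M\mathcal A(v_0)\ge ME_{\rm at},\qquad\|(H_{\pi_0}-\mu)\Phi_{\pi_0}\|^2\le CMe^{-cr}.\tag{2.3}
$$
For a perfect matching, the potential created on $B_i$ by the other atoms is
$$
-\frac1{2|x-X_{i'}|}+\frac12\sigma_{i'}*|x|^{-1}+\sum_{j\ne i,i'}\sigma_j*|x|^{-1}.
$$
Each convolution is $O(R^{-4})$ on $B_i$ by Lemma 2.3(3). With Lemma 2.3(2), we obtain
$$
F_\pi(\Phi_\pi)=E_X(P_\pi),\qquad\big\|\big(H_\pi-\mu+\tfrac1{2R}\big)\Phi_\pi\big\|^2\le CM^3R^{-8}.\tag{2.4}
$$

**Lemma 2.4.** *If $|\mu'-\mu|\le1/R$, then for all nonnegative $\phi\in H^1(\mathbb R^3)$,*
$$
F_\pi(\phi)-\mu'(\|\phi\|^2-M)\ge F_\pi(\Phi_\pi)+c\|\phi-\Phi_\pi\|^2-C\|(H_\pi-\mu')\Phi_\pi\|^2 .
$$

*Proof.* Write $\Phi=\Phi_\pi$, $H=H_\pi$, $w=\phi-\Phi$ and $f=\phi^2-\Phi^2$. We have the identity
$$
F_\pi(\phi)-\mu'(\|\phi\|^2-M)-F_\pi(\Phi)=2\langle w,(H-\mu')\Phi\rangle+\langle w,(H-\mu')w\rangle+\tfrac14(D+D_\pi)(f,f).
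$$
It suffices to bound the sum of the last two terms from below by $c\|w\|^2$.

The kernel of $D_\pi$ lies between $0$ and $C/R$. Since $f\ge-\Phi^2$ and $f=2\Phi w+w^2$, we have
$$
\|f_-\|_{L^1}\le\min(M,2\sqrt M\|w\|),\qquad\|f_+\|_{L^1}\le2\sqrt M\|w\|+\|w\|^2 .
$$
Hence $D_\pi(f,f)\ge-CR^{-1}\|f_+\|_{L^1}\|f_-\|_{L^1}\ge-CMR^{-1}\|w\|^2$.

Take a smooth partition $\chi_0^2+\sum_i\chi_i^2=1$ with nonnegative functions and gradients $O(1/r)$, where $\chi_i=1$ on $B_i$ and $\chi_i=0$ outside $B(X_i,2r)$. Let $u_i=u(\cdot-X_i)$ and $v_i=1_{B_i}\Phi$, and decompose $\chi_iw=a_iu_i+w_i^\perp$ with $w_i^\perp\perp u_i$.

On the support of $\chi_i$, the operator $H$ differs from the translate of $h$ by a potential of size $O(M/R)$. This follows from Lemma 2.3(1) and Hardy's inequality. On the support of $\chi_0$, the potential of $H$ is at least $-M/r$. The IMS localization formula then gives
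$$
\langle w,(H-\mu')w\rangle\ge c\sum_i\|w_i^\perp\|^2+|\mu|\,\|\chi_0w\|^2-\frac{CM}r\|w\|^2 .\tag{2.5}
$$

It remains to control the $a_i$. We have
$$
\chi_i\phi=(1+a_i)v_i+g_i,\qquad\|g_i\|\le\|w_i^\perp\|+CR^{-2}|a_i| .
$$
Moreover $0\le\langle\chi_i\phi,u_i\rangle=\langle v_i,u_i\rangle+a_i\le1+a_i$. Fix a nonzero $0\le\zeta\in C_c^\infty(B(0,1))$, let $\zeta_i=\zeta(\cdot-X_i)$, and consider the seminorm $|g|_i=(\int\zeta_ig^2)^{1/2}$. Then $|v_i|_i\ge c$, and
$$
\big||\phi|_i-(1+a_i)|v_i|_i\big|\le C\|g_i\|,\qquad\big||\phi|_i-|v_i|_i\big|\le C\Big|\int\zeta_if\Big| .
$$
Thus $|a_i|\le C(\|w_i^\perp\|+|\int\zeta_if|)$. Applying $|\int\psi f|\le C\|\nabla\psi\|D(f,f)^{1/2}$ to linear combinations $\psi$ of the $\zeta_i$, which have disjoint supports, we get $\sum_i|\int\zeta_if|^2\le CD(f,f)$.

Together with (2.5), this bounds the last two terms of the identity from below by $(c-CM/r)\|w\|^2$. Since $M/r\le C_0^{-1/2}$, the result follows. ∎

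### 2.3. Exchange energy and rigidity

We now work under Assumption 2.2. The distance from $P$ to a paired state will be measured by
$$
\Theta(P)=\operatorname{Tr}(P-P^2)+t_0+\sum_i(t_i^2-b_{ii}^2)+\sum_{i,j\text{ distant}}b_{ij}^2 ,
$$
all of whose terms are nonnegative. Let $\Sigma_\pi(P)$ be the sum of $b_{ij}^2$ over the ordered adjacent pairs that lie in different elements of $\pi$, and let $\lambda=(R+2r)^{-1}$.

**Lemma 2.5.** *For $P\in\mathcal K$, and for $\pi$ equal to $\pi_0$ or to a perfect matching,*
$$
E_X(P)\ge F_\pi(\sqrt\rho)+\lambda\Big(\sum_{A\in\pi}t_A^2-\operatorname{Tr}P\Big)+\frac{\Theta(P)-t_0}{4R}-5R^{-3/2}\Sigma_\pi(P).
$$

*Proof.* Write the exchange integral as
$$
\lambda\operatorname{Tr}P-\lambda\operatorname{Tr}(P-P^2)+\iint k|P|^2,\qquad k(x,y)=|x-y|^{-1}-\lambda .
$$
We split the last integral into four regions.

- On $B_A\times B_A$ we have $k\ge0$, and $k\ge\frac1{4r}$ on $B_i\times B_i$. By (2.1), this region contributes at most
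$$
\tfrac14D(1_{B_A}\rho,1_{B_A}\rho)-\lambda t_A^2-\tfrac1{4r}\sum_{i\in A}(t_i^2-b_{ii}^2).
$$
- If $x$ or $y$ belongs to $B_0$, we use $k|P|^2\le\frac14\rho(x)\rho(y)|x-y|^{-1}$.
- On $B_i\times B_j$ with $i\sim j$ in different elements of $\pi$, we have $k\le5rR^{-2}$.
- On $B_i\times B_j$ with $i,j$ distant, we have $|x-y|\ge\sqrt2R-2r$, and so $k\le-\frac1{4R}$.

The terms involving $\rho(x)\rho(y)|x-y|^{-1}$ add up to $\frac14(D-D_\pi)(\rho,\rho)$. The first inequality in (2.1) concludes the proof. ∎

Let $\xi_j\in L^2(B_j)$ be a normalized eigenvector for the largest eigenvalue $s_j$ of $P_{jj}$, and let $\Pi_j=|\xi_j\rangle\langle\xi_j|$. Since $P^2\le P$ and $b_{jj}^2\le s_jt_j$,
$$
\|(1_{B_j}-\Pi_j)P\|_{\rm F}^2\le t_j-s_j\le(t_j^2-b_{jj}^2)/t_j .\tag{2.6}
$$
This estimate does not use Assumption 2.2.

**Lemma 2.6.** *There is a universal $\eta_0>0$ with the following property. If $\Theta(P)\le\eta_0$ and $|t_i-\frac12|\le\eta_0$ for all $i$, then the adjacent pairs with $b_{ij}\ge\frac15$ form a perfect matching $\pi(P)$. All other adjacent pairs satisfy $b_{ij}^2\le C\Theta(P)\le\frac1{100}$. In particular, $\Sigma_{\pi(P)}(P)\le CM\Theta(P)$.*

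*Proof.* Write $\Theta=\Theta(P)$. We have $\|P1_{B_0}\|_{\rm F}^2\le t_0$ and
$$
t_j=\sum_ib_{ij}^2+\|1_{B_j}P1_{B_0}\|_{\rm F}^2+\operatorname{Tr}\big(1_{B_j}(P-P^2)\big).
$$
Hence $\sum_{i\sim j}b_{ij}^2\ge t_j-t_j^2-\Theta$. A site has at most six neighbors, so for $\eta_0$ small each $j$ has a neighbor $i$ with $b_{ij}\ge\frac15$.

Let $k\ne i$ be another neighbor of $j$. The sites $i$ and $k$ are distant because $\mathbb Z^3$ is bipartite. Expanding $P^2$ gives
$$
P_{ij}P_{jk}=P_{ik}-(P-P^2)_{ik}-1_{B_i}P1_{B_0}P1_{B_k}-\sum_{l\ne j}P_{il}P_{lk}.
$$
Each of the first three terms on the right has Hilbert-Schmidt norm at most $\sqrt\Theta$. As there is no cycle of length four, every $l\ne j$ is distant from $i$ or from $k$. The last sum therefore splits into two parts, each of norm at most $\sqrt\Theta$. Thus $\|P_{ij}P_{jk}\|_{\rm F}\le5\sqrt\Theta$.

Set $\beta_l=\|1_{B_l}P\xi_j\|$. By (2.6), we have $b_{lj}^2\le\beta_l^2+4\Theta$ and
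$$
\beta_i\beta_k=\|P_{ij}\Pi_jP_{jk}\|_{\rm F}\le7\sqrt\Theta .
$$
For $\eta_0$ small, $\beta_i\ge\frac16$, and therefore $b_{kj}^2\le C\Theta\le\frac1{100}$. Each site thus has exactly one neighbor with $b_{ij}\ge\frac15$. Since $b_{ij}=b_{ji}$, these pairs form a perfect matching. ∎

## 3. Asymptotics and analysis of complexity

### 3.1. The leading order

We begin with an arbitrary geometry. The next result is not needed for the hardness proof, but it explains why a high order of expansion is required.

**Theorem 3.1.** *Let $x_1,\dots,x_M$ be distinct points, with $M$ even. As $R\to\infty$,*
$$
I(Rx_1,\dots,Rx_M)=ME_{\rm at}-\frac1{2R}\max_\pi\sum_{\{i,j\}\in\pi}\frac1{|x_i-x_j|}+o(R^{-1}),
$$
*where $\pi$ ranges over all partitions of $\{1,\dots,M\}$ into pairs.*

*Proof.* By scaling, we may assume that $|x_i-x_j|\ge1$. For the upper bound, use $P_\pi$ with all the $v_{\omega_i}$ replaced by $v_0$.

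Conversely, let $P\in\mathcal M_N$ have energy within $R^{-2}$ of the infimum. By (2.1), Lemma 2.4 and (2.3),
$$
E_X(P)\ge ME_{\rm at}+c\|\sqrt\rho-\Phi_{\pi_0}\|^2+\frac1{2r}\sum_i(t_i^2-b_{ii}^2)-\sum_{i\ne j}\frac{b_{ij}^2}{R|x_i-x_j|-2r}-o(R^{-1}).
$$
The last sum is $O(1/R)$ for fixed $M$. Hence $t_i\to\frac12$, $t_0\to0$ and $t_i^2-b_{ii}^2\to0$. By (2.6), $\|(1-\sum_j\Pi_j)P\|_{\rm F}\to0$. Along a subsequence, the matrix $(2\langle\xi_i,P\xi_j\rangle-\delta_{ij})$ therefore converges to a Hermitian unitary matrix $Y$ with zero diagonal. For $i\ne j$, we have $4b_{ij}^2\to y_{ij}:=|Y_{ij}|^2$.

We have $\sum_jy_{ij}=1$ for every $i$. Let $S$ be a set of odd cardinality. The eigenvalues of the block $Y_{SS}$ lie in $[-1,1]$ and sum to zero. By parity, every extreme point of the polytope defined by these constraints has a zero coordinate. Convexity then gives
$$
\sum_{i,j\in S}y_{ij}=\operatorname{Tr}Y_{SS}^2\le|S|-1 .
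$$
Edmonds' theorem [7] states that a symmetric nonnegative array satisfying these two families of constraints is a convex combination of indicators of partitions into pairs. The lower bound follows. ∎

The maximum in Theorem 3.1 can be found in polynomial time [7]. Hard instances must therefore be sought among geometries with many tied matchings.

### 3.2. Kekulé structures

To handle several molecules at once later on, we let the number of electrons vary. Set
$$
\kappa=2\mu-R^{-1}+\lambda<0,\qquad G(P)=E_X(P)-\kappa(\operatorname{Tr}P-N),\qquad E^0=ME_{\rm at}-\frac M{4R}.
$$

**Theorem 3.2.** *There is a universal $\eta>0$ such that the following holds under Assumptions 2.1 and 2.2.*

1. *Every $P\in\mathcal K$ with $G(P)\le E^0+\eta/R$ satisfies the hypotheses of Lemma 2.6, and*
$$
G(P)\ge E_X(P_{\pi(P)})-CM^3R^{-8}.
$$
2. *Every perfect matching $\pi$ satisfies $E_X(P_\pi)\le E^0+\eta/(2R)$.*
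3. *Both $I(X)$ and $\inf_{\mathcal K}G$ are equal to*
$$
NI_2(R)+p^2R^{-7}\min_\pi W(\pi)+O(M^3R^{-8}).
$$

*Proof.* Take $\eta=\eta_0/8$. Statement (2) follows from (2.2) for $C_0$ large. Let $\phi=\sqrt\rho$, so that $\|\phi\|^2-M=2(\operatorname{Tr}P-N)$. We apply Lemmas 2.4 and 2.5 twice.

First take $\pi=\pi_0$ and $\mu'=\kappa/2=\mu+O(R^{-3/2})$, and let $w=\phi-\Phi_{\pi_0}$. We have
$$
\sum_it_i^2-\operatorname{Tr}P\ge-\frac M4-t_0,\qquad t_0\le\frac12\|w\|^2,\qquad\Sigma_{\pi_0}(P)\le\operatorname{Tr}P\le M+\|w\|^2 .
$$
Using (2.3), we obtain for all $P\in\mathcal K$
$$
G(P)\ge E^0+c\|w\|^2+\frac{\Theta(P)}{4R}-CMR^{-3/2}.
$$
If $G(P)\le E^0+\eta/R$, it follows that $\Theta(P)\le4\eta+CC_0^{-1/2}\le\eta_0$ and $\|w\|^2\le C/R$. The latter bound gives $|t_i-\frac12|\le\eta_0$, so Lemma 2.6 applies.

Now take $\pi=\pi(P)$ and $\mu'=\mu-\frac1{2R}$, so that $\kappa=2\mu'+\lambda$. From $t_A^2\ge2t_A-1$ we get
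$$
\sum_{A\in\pi}t_A^2-\operatorname{Tr}P\ge\operatorname{Tr}P-N-2t_0 .
$$
Lemmas 2.5 and 2.6 yield
$$
G(P)\ge F_\pi(\phi)-\mu'(\|\phi\|^2-M)-\frac{Ct_0}R+\frac1R\Big(\frac14-\frac{CM}{\sqrt R}\Big)\Theta(P).
$$
The last term is nonnegative by Assumption 2.1, and $t_0\le\frac12\|\phi-\Phi_\pi\|^2$. Lemma 2.4 and (2.4) now prove (1).

Statements (1) and (2), together with (2.2), give (3) with $\varepsilon(R)$ in place of $I_2(R)$. The case of two adjacent sites shows that $I_2(R)=\varepsilon(R)+O(R^{-8})$, which completes the proof. ∎

### 3.3. Reduction from MAX-CUT

Let $\mathcal G$ be a graph with vertices $1,\dots,n$ and edges $\{\alpha_k<\alpha_k'\}$, $k=1,\dots,m$. We assume that no vertex is isolated, so that $n\le2m$. Computing the size $\operatorname{mc}(\mathcal G)$ of a maximum cut is NP-hard [8].

A ring of even length has exactly two perfect matchings, and we use it as a spatially extended Ising spin. As in Barahona's work on spin glasses [1], two layers are enough. For an even integer $\ell\ge4m$, let $\Lambda$ be the set of lattice points on the boundaries of the rectangles
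$$
[2\alpha\ell,(2\alpha+1)\ell]\times\{0\}\times[0,(2m+2)\ell],\qquad\alpha=1,\dots,n\quad\text{(vertex rings)},
$$
$$
[2\alpha_k\ell,2\alpha'_k\ell]\times\{2\}\times[2k\ell,(2k+1)\ell],\qquad k=1,\dots,m\quad\text{(edge rings)}.
$$
Different rings are at distance at least $2$ from each other. Hence Assumption 2.2 holds, with $M\le Cm^2\ell$.

We call the first coordinate horizontal and the third vertical. A ring has sign $+1$ if its lower left corner is matched upwards, and sign $-1$ otherwise. The perfect matchings $\pi$ of $\Lambda$ are parametrized by the signs $s_\alpha$ of the vertex rings and $\tau_k$ of the edge rings.

**Lemma 3.3.** *There is a computable universal constant $J>0$, and a number $W_0$ independent of the signs, such that*
$$
W(\pi)=W_0+J\ell\sum_{k=1}^m\tau_k(s_{\alpha_k}-s_{\alpha'_k})+O(m^2).
$$

*Proof.* A matched pair has $T=2$, so we may sum over all pairs of sites at the cost of a constant. Split $\Lambda$ into $O(m)$ corners and $O(m)$ open sides. Along an open side, the vectors $\omega_i$ are parallel to the side and alternate. All side lengths are even. Hence, for a ring of sign $s$, the vector at height $z$ is $s(-1)^z\mathbf e_3$ on the left side and $-s(-1)^z\mathbf e_3$ on the right side.

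The interaction of a side with itself does not depend on the signs. Using $|T|\le2|z|^{-3}$, each of the following interactions is $O(1)$:

- a corner with a corner or with a side;
- two perpendicular sides, because $\sum_{k\in\mathbb Z^2\setminus\{0\}}|k|^{-3}<\infty$;
- two parallel sides at distance at least $\ell$, for which the sum is $O(m\ell\cdot\ell^{-2})$.

The remaining terms couple the left and right sides of the edge ring $k$ with the left sides of the vertex rings $\alpha_k$ and $\alpha_k'$, respectively. These sides are at distance $2$, and the vertex side extends at least $\ell$ beyond the edge side in both directions. The two terms are therefore $J\ell\tau_ks_{\alpha_k}+O(1)$ and $-J\ell\tau_ks_{\alpha_k'}+O(1)$, where
$$
J=\sum_{z\in\mathbb Z}(-1)^z\vartheta(z),\qquad\vartheta(z)=\frac{4-2z^2}{(4+z^2)^{5/2}} .
$$
The function $-\vartheta$ is positive and decreasing on $[3,\infty)$. The terms with $|z|\ge3$ thus have a positive sum, and
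$$
J\ge\vartheta(0)-2\vartheta(1)+2\vartheta(2)=\frac18-\frac4{5^{5/2}}-\frac1{8^{3/2}}>0.009 .\qquad∎
$$

Let $\pi_+$ be the matching in which all signs are $+1$. Minimizing first over $\tau$ and then over $s$, we find
$$
W(\pi_+)-\min_\pi W(\pi)=2J\ell\operatorname{mc}(\mathcal G)+O(m^2).\tag{3.1}
$$

We can now prove the main result.

**Theorem 3.4.** *Let $\delta>0$. Suppose that a polynomial-time algorithm returns a number within $M^{1-\delta}$ of $I(X)$ for every set $X\subset\mathbb Z^3$ of even cardinality $M$, given with coordinates in unary. Then* P = NP.

*Proof.* We first improve the accuracy of the algorithm by running it on many copies of a molecule. Some care is needed, because the restricted model is not additive over distant fragments in general.

Let $X=R\Lambda$ satisfy Assumptions 2.1 and 2.2, with $R$ an integer. Let $X^K$ be the union of the translates $X+kL\mathbf e_1$, $k=1,\dots,K$, where $L\ge10\operatorname{diam}X$. Direct sums of translates of $P_\pi$ give
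$$
I(X^K)\le K\min_\pi E_X(P_\pi)+C(KM)^2/L .
$$

For the converse, take a smooth partition $\chi_0^2+\sum_k\chi_k^2=1$. Here $\chi_k$ equals $1$ within distance $L/8$ of the $k$-th copy, and vanishes beyond distance $L/4$. Let $P\in\mathcal M_{KN}$ and $P_k=\chi_kP\chi_k$. By (2.1), the electronic interaction has the nonnegative integrand
$$
\big(\tfrac12\rho(x)\rho(y)-|P(x,y)|^2\big)\,|x-y|^{-1}.
$$
It is therefore at least the sum of the interactions of $P_1,\dots,P_K$. The IMS error, the attraction between different copies and the attraction of $P_0$ are all $O((KM)^2/L)$. Hence
$$
E_{X^K}(P)\ge\sum_{k=1}^K\big(\inf_{\mathcal K}G+\kappa(\operatorname{Tr}P_k-N)\big)-\frac{C(KM)^2}L\ge K\inf_{\mathcal K}G-\frac{C(KM)^2}L ,
$$
where we used $\kappa<0$ and $\sum_{k\ge1}\operatorname{Tr}P_k\le KN$. By Theorem 3.2 and (2.2),
$$
|I(X^K)/K-I(X)|\le CM^3R^{-8}+CKM^2/L .
$$
Choose $K=(MR^8)^{\lceil1/\delta\rceil}$, and choose $L$ with $L\ge KM^2R^8$ as well. Dividing the output of the algorithm on $X^K$ by $K$, we obtain $I(X)$ within $CM^3R^{-8}$. The time taken is polynomial in $M$, $R$ and the size of the coordinates of $\Lambda$.

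Given $\mathcal G$, construct $\Lambda$ as above with $\ell=2C_1m^2$, and set $R=C_2M^3$, where $C_1$ and $C_2$ are large fixed integers. We apply the preceding procedure three times, with this value of $R$.

1. The set $\{0,\mathbf e_1\}$ gives $I_2(R)$ within $O(R^{-8})$.
2. The set $\{0,\mathbf e_1,3\mathbf e_1,4\mathbf e_1\}$ has a single perfect matching, for which $W=\frac9{32}-\frac4{27}\ne0$. By Theorem 3.2, it gives $p^2$ within $O(1/R)$.
3. The set $\Lambda$ then gives $\min_\pi W(\pi)$ within $O(M^3/R)=O(1/C_2)$, since $|W|\le M^2$.

The numbers $W(\pi_+)$ and $J$ can be computed to any inverse polynomial accuracy in polynomial time. For $C_1$ and $C_2$ large, (3.1) determines $\operatorname{mc}(\mathcal G)$ within $\frac13$, and hence exactly. ∎

### 3.4. Consequences for the algorithms

Theorem 3.4 applies to any polynomial-time combination of basis selection, initial guess, SCF or direct minimization steps, acceleration and restarts. If randomization is allowed, the same proof gives NP $\subset$ BPP. For descent methods, the obstruction can also be seen directly, without any complexity assumption.

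**Proposition 3.5.** *Under Assumptions 2.1 and 2.2, define for each perfect matching $\pi$ the cell*
$$
\mathcal C_\pi=\{P\in\mathcal M_N\mid E_X(P)\le E^0+\eta/R,\ \pi(P)=\pi\}.
$$

1. *A sequence in $\mathcal M_N$ that starts in $\mathcal C_\pi$, has nonincreasing energy and satisfies $\|P^{k+1}-P^k\|_{\rm F}<\frac1{10}$ stays in $\mathcal C_\pi$.*
2. *Let $\mathcal V\subset H^1(\mathbb R^3)$ be a finite-dimensional space containing the $6M$ functions $v_{\pm\mathbf e_l}(\cdot-X_i)$. The problem discretized in $\mathcal V$ has a local minimizer in every cell $\mathcal C_\pi$, with energy $NI_2(R)+p^2R^{-7}W(\pi)+O(M^3R^{-8})$.*

*Proof.* The $b_{ij}$ are $1$-Lipschitz for $\|\cdot\|_{\rm F}$. By Theorem 3.2 and Lemma 2.6, the cells partition the sublevel set and lie at mutual distances at least $\frac15-\frac1{10}$. This proves (1).

After discretization, each cell is compact and contains $P_\pi$, whose energy is strictly below $E^0+\eta/R$. A minimizer over the cell is therefore a local minimizer. Its energy is given by Theorem 3.2(1) and (2.2). ∎

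**Remark 3.6.** In a given basis, the gradient descent of [3, Section 3.1] satisfies the conditions in (1) when its step is small enough. It then keeps the Kekulé structure of any starting point that lies in a cell. A union of $M/8$ separated rings of eight atoms has $2^{M/8}$ cells. For the molecules of Section 3.3, selecting a cell of lowest energy amounts to finding a maximum cut.

## 4. Unrestricted and correlated models

The pairing mechanism is specific to closed shells. For the other variants of Hartree-Fock theory we use positive ions, whose energy is governed by classical electrostatics.

Consider $M$ protons and $N_e\le M$ electrons with spin. Let $I^{\rm S}(X,N_e)$ be the bottom of the spectrum of the many-body Hamiltonian, including $U_X$. Let $I^{\rm HF}(X,N_e)\ge I^{\rm S}(X,N_e)$ be either the general Hartree-Fock energy, or the unrestricted one with any prescribed numbers of up and down electrons.

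**Theorem 4.1.** *Let $\delta>0$. Given $X\subset\mathbb Q^3$, $N_e$ and $a\in\mathbb Q$, it is NP-hard to distinguish between the cases $I^{\rm HF}(X,N_e)\le a$ and $I^{\rm S}(X,N_e)\ge a+M^{1-\delta}$.*

Every model whose energy lies between $I^{\rm S}$ and $I^{\rm HF}$ is therefore hard as well. This includes multiconfiguration SCF methods with optimized orbitals.

### 4.1. Reduction to point charges

For points $x_1,\dots,x_M$, define
$$
\mathcal E=\min_{|S|=M-N_e}\ \sum_{\{i,j\}\subset S}|x_i-x_j|^{-1},\qquad\varsigma=1+\max_i\sum_{j\ne i}|x_i-x_j|^{-1}.
$$
The set $S$ represents the protons that carry no electron.

**Lemma 4.2.** *If $|x_i-x_j|\ge1$ and $R\ge C\varsigma^{3/2}$, then both $I^{\rm S}$ and $I^{\rm HF}$ at $X_i=Rx_i$ are equal to $-N_e/2+\mathcal E/R+O(M\varsigma R^{-4/3})$.*

*Proof.* In this proof $r=R^{2/3}$. For the upper bound, put a radial $1s$ orbital, truncated at radius $r$, on each proton outside an optimal $S$. The supports are disjoint, so the spins play no role, and Newton's theorem gives the claim.

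For the lower bound, apply the IMS formula in each electronic variable, with a partition at scale $r$ as in Lemma 2.4. The error is $O(Mr^{-2})$. In each term, some number $n_i$ of electrons is localized near $X_i$, and the state is antisymmetric within each group. Mark one electron in each nonempty group, and let $k$ be the total number of unmarked electrons, including those far from all nuclei.

The energy of $n\ge1$ electrons around one proton is at least $-n/2+c(n-1)$. For $n=2$, this holds because the repulsion strictly raises the isolated eigenvalue $-1$. For $n\ge3$, the Pauli principle gives the lower bound $-1-(n-2)/8$.

Discard the remaining repulsion terms that involve an unmarked electron. The attraction of such an electron by the nuclei outside its group is at most $C\varsigma/r$. The marked electrons and the nuclei of different groups interact through
$$
R^{-1}\sum_{\{i,j\}\subset S}|x_i-x_j|^{-1}+O(M\varsigma rR^{-2}),\qquad S=\{i\mid n_i=0\}.
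$$
Since $|S|\ge M-N_e$, this sum is at least $\mathcal E$. The total energy is thus at least
$$
-N_e/2+\mathcal E/R+k(c-C\varsigma/r)-CM\varsigma R^{-4/3},
$$
and the third term is nonnegative. ∎

### 4.2. Encoding a graph

We represent a spin by an electron choosing between two positions, a device that goes back to [17]. Related complexity questions for classical charges are studied in [12]. We give a self-contained construction because we need an inverse polynomial gap.

*Proof of Theorem 4.1.* Let $\mathcal G$ be as in Section 3.3. Let $A$ be its signed incidence matrix, with $A_{\alpha_kk}=1$, $A_{\alpha'_kk}=-1$ and zeros elsewhere.

*Step 1: Ising dipoles.* Set $q=C_1m^2$, $Q=C_2m^3q^3$ and $L=4mQ$, with $C_1,C_2$ large integers. For integers $|t|\le L$, consider:

- the vertex wires $\{(t,\alpha Q,0)\}$, with axis $\mathbf e_1$;
- the edge wires $\{(kQ,t,q)\}$, with axis $\mathbf e_2$.

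Whenever $A_{\alpha k}\ne0$, delete the two sites $(kQ+q,\alpha Q,0)$ and $(kQ,\alpha Q+A_{\alpha k}q,q)$. Denote the remaining sites by $y_1,\dots,y_\nu$ and their axes by $\omega_1,\dots,\omega_\nu$. For $s\in\{\pm1\}^\nu$, let
$$
\widetilde W(s)=\sum_{a<b}s_as_bT(y_a-y_b;\omega_a,\omega_b).
$$

All couplings within a wire are negative, and those between consecutive sites are at most $-\frac14$. The couplings between different wires have total absolute value $O(m^2/q+m^3/Q)<\frac14$. Minimizers are therefore constant on each wire, with values $s_\alpha$ and $\tau_k$.

For such configurations, two parallel wires interact through $O(m/Q)$. For two perpendicular wires, view each as a full wire minus its deleted sites. The kernel $-3z_1z_2|z|^{-5}$ is odd in both $z_1$ and $z_2$. Hence its sum over a full wire, at any site of the other wire, is $O(L^{-2})$. Up to $O(m/Q)$, only the interaction of the two sites deleted at the crossing remains, and it equals $3^{-3/2}q^{-3}A_{\alpha k}s_\alpha\tau_k$. Summing and minimizing, we get
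$$
\widetilde W(1,\dots,1)-\min\widetilde W=2\cdot3^{-3/2}q^{-3}\big(\operatorname{mc}(\mathcal G)+O(1/C_2)\big).\tag{4.1}
$$

*Step 2: protons.* Let $d=(C_3\nu^2q^3)^{-1}$ with $C_3$ a large integer. Replace each site $y_a$ by a unit with two poles $z_{a,\pm}=y_a\pm\frac d2\omega_a$. For a pole $z$, let $U_z=\frac32\sum|z-z'|^{-1}=O(\nu)$, where $z'$ runs over the poles of the other units. Place two protons at $z$ and $z+\ell_z\mathbf e_3$, with $\ell_z$ rational and
$$
\ell_z^{-1}=d^{-5}-U_z+O(d^3).
$$
Take $N_e=\nu$ electrons.

Up to $O(\nu)$, the least internal energy of a unit holding $k=0,1,2,3,4$ electrons is
$$
2d^{-5}+4/d,\qquad d^{-5}+2/d,\qquad1/d,\qquad0,\qquad0 .
$$
Add the term $(k-1)(d^{-5}+\frac3{2d})$, whose sum over the units vanishes when $N_e=\nu$. Every $k\ne1$ then costs at least $\frac1{2d}$ more than $k=1$. This exceeds all the other contributions, which are $O(\nu^2)$. Minimizers thus have one electron per unit. With the added term, the same is true when the total number of electrons is free.

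Suppose that the electron of unit $a$ sits at the pole $z_{a,s_a}$. The poles then carry the charges $\frac32\mp\frac{s_a}2$, and the internal energy is $\ell_{z_{a,-s_a}}^{-1}+2/d+O(d^3)$. The interaction between units has the linear part $-\frac12\sum_as_a(U_{z_{a,+}}-U_{z_{a,-}})$, which our choice of $\ell_z$ cancels. By Taylor's formula, the total energy is
$$
\text{const}+\tfrac14d^2\,\widetilde W(s)+O(\nu^2d^3).
$$
For $C_2$ and $C_3$ large, (4.1) gives
$$
\mathcal E=\mathcal E_+-\gamma\big(\operatorname{mc}(\mathcal G)+\theta\big),\qquad\gamma=\frac{d^2}{2\cdot3^{3/2}q^3},\qquad|\theta|\le\frac15,
$$
where $\mathcal E_+$ is the energy of an explicit configuration with all $s_a=1$.

*Step 3: amplification.* Take $K$ copies of this system and $K\nu$ electrons. By Step 2, the classical minimum is $K\mathcal E$ up to the interaction between copies. A polynomially large separation makes this interaction smaller than $\gamma/100$, and keeps $\varsigma$ bounded by a polynomial in $m$ that does not depend on $K$.

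Rescale so that all distances are at least one, and apply Lemma 4.2. One unit of cut now changes the energy by $K\gamma'/R$, with $1/\gamma'$ polynomial in $m$, while the error is $O(K\nu\varsigma R^{-4/3})$. Choose $R$ polynomially large, so that the error is below $K\gamma'/(100R)$. Then choose $K$ polynomially large, so that $K\gamma'/R\ge10(4K\nu)^{1-\delta}$. For any integer $k_0$, this yields a computable threshold $a$ that separates $\operatorname{mc}(\mathcal G)\ge k_0$ from $\operatorname{mc}(\mathcal G)\le k_0-1$, as required. ∎

## 5. Conclusion

The hardness of Hartree-Fock theory is not an artifact of abstract coefficients or of poorly chosen bases. It is present in the closed-shell model of neutral hydrogen clusters, and it persists at accuracies far coarser than chemical accuracy. Unless P = NP, neither SCF nor direct minimization methods can have a polynomial-time guarantee of reaching the ground state energy for all molecules. Such a guarantee needs further hypotheses, for instance the proximity of the initial guess assumed in [3].

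Our results have three limitations. First, they concern the worst case, and the bond lengths grow polynomially with the size of the graph; we do not prove hardness at a fixed lattice spacing. Second, neutrality is obtained only for the closed-shell model, since the molecules of Section 4 are charged. Third, we address global minimization, and do not determine the complexity of computing some local minimizer to high precision.

## Appendix: proof of Lemma 2.3

The map $v\mapsto(h[v]-\mu)v$ is a continuous cubic polynomial from $H^2$ to $L^2$. Its derivative at $u$ is
$$
\mathcal L\psi=(h-\mu)\psi+u\,\big((u\psi)*|y|^{-1}\big).
$$
The first term is nonnegative, has kernel $\mathbb Ru$, and is at least $c$ on $u^\perp$. The second is bounded and nonnegative, and its expectation in $u$ is $D(u^2,u^2)>0$. Hence $\mathcal L\ge c$. Moreover, $\mathcal L$ commutes with orthogonal transformations of $\mathbb R^3$.

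For $|y|\le r$,
$$
\frac1{2|y-R\omega|}=\frac1{2R}+\frac{f_1(y)}{R^2}+\frac{f_2(y)}{R^3}+O\Big(\frac{|y|^3}{R^4}\Big),\qquad f_1=\frac{y\cdot\omega}2,\quad f_2=\frac{3(y\cdot\omega)^2-|y|^2}4 .\tag{A.1}
$$
Let $\psi_k=\mathcal L^{-1}(f_ku)\in H^2$ for $k=1,2$. This function has angular momentum $k$, so it is orthogonal to $u$. It solves
$$
(h-\mu)\psi_k=\big(f_k-(u\psi_k)*|y|^{-1}\big)u ,
$$
and the right-hand side decays exponentially. The potential of $h$ vanishes at infinity and $\mu<0$. Comparison with $Ce^{-c|y|}$ therefore shows that $\psi_k$ decays exponentially. By the equation, so do its local $H^2$ norms. The same holds for $u$.

Let $\chi$ be a smooth radial cutoff at scale $r$, equal to $1$ on $B(0,r/2)$ and supported in $B(0,r)$. Define $v_0$ and $v_\omega$ by normalizing $\chi u$ and $\chi(u+R^{-2}\psi_1+R^{-3}\psi_2)$. By orthogonality, the second normalization factor is $1+O(R^{-4})$. Thus
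$$
v_\omega=u+R^{-2}\psi_1+R^{-3}\psi_2+O(R^{-4})
$$
in $H^2$ and in $L^2$ with any fixed polynomial weight. This gives (1), as well as
$$
(h[v_\omega]-\mu)v_\omega=(R^{-2}f_1+R^{-3}f_2)u+O(R^{-4})\quad\text{in }L^2 .
$$
Together with (A.1), this proves (2).

Finally, $\sigma_\omega$ has integral zero, and $\sigma_\omega=2R^{-2}u\psi_1+O(R^{-3})$ in $L^1$ with any fixed polynomial weight. By axial symmetry, $\int2y\,u\psi_1=p\,\omega$, where
$$
p=\big\langle(y\cdot\omega)u,\ \mathcal L^{-1}\big((y\cdot\omega)u\big)\big\rangle>0 .
$$
This proves (3). ∎
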